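\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Or}{{\rm O}^+}
\newcommand{\DL}{\mathcal{D}_L}
\newcommand{\FL}{\mathcal{F}_L}
\newcommand{\V}{\mathsf{V}}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[The sharp bound for orthogonal modular varieties]{Orthogonal modular varieties of dimension at least 23 are of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the modular variety of an arithmetic group for a rational quadratic form of signature $(2,n)$ is of general type as soon as $n\geq23$. This replaces the bound $n\geq108$ of Ma, and it is optimal: the odd unimodular lattice of signature $(2,22)$ gives a uniruled variety.
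\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Main results}

Arithmetic quotients of a Hermitian symmetric domain tend to be of general type when the dimension is large. We determine, for quotients of orthogonal type, the exact dimension from which there is no exception.

For an integral lattice $L$ of signature $(2,n)$, let $\DL$ be a connected component of
\[
\{[\omega]\in\mathbb{P}(L\otimes\mathbb{C}) \mid (\omega,\omega)=0,\ (\omega,\bar\omega)>0\}.
\]
We write $\Or(L)$ for its stabilizer in ${\rm O}(L)$, and $\FL=\Or(L)\backslash\DL$.

\begin{theorem}\label{main}
If $n\geq23$, then $\FL$ is of general type for every integral lattice $L$ of signature $(2,n)$. This fails for $n=22$, where $\mathcal{F}_{I_{2,22}}$ is uniruled.
\end{theorem}

Every arithmetic group preserves a lattice, so we obtain the following.

\begin{corollary}
Let $V$ be a rational quadratic space of signature $(2,n)$ with $n\geq23$. Then $\Gamma\backslash\mathcal{D}_V$ is of general type for all arithmetic subgroups $\Gamma$ of $\Or(V)$.
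\end{corollary}

Ma \cite{Ma} proved these statements for $n\geq108$. He also showed that there are only finitely many exceptional lattices, up to scaling, with $n\geq21$ or $n=17$. Theorem \ref{main} confines them to $n=17,21,22$.

Better bounds were known for unimodular lattices. Gritsenko, Hulek and Sankaran \cite{GHS2} proved that $\mathcal{F}_{II_{2,n}}$ has negative Kodaira dimension for $n\leq18$ and is of general type for $n\geq42$. M\"uller and Scheithauer \cite{MS} recently settled $n=26$, and also $n=34$ under a hypothesis on the number of chiral lattices of rank $32$. The variety $\mathcal{F}_{I_{2,n}}$ was known to be unirational for $n\leq20$, and of general type for $n=23,24$ and $n\geq39$ (\cite[\S7.2]{Ma}). Both series can now be completed (see \S\ref{ssec:odd}).

\begin{corollary}\label{unimodular}
The variety $\mathcal{F}_{II_{2,n}}$ is of general type exactly when $n\geq26$. The variety $\mathcal{F}_{I_{2,n}}$ is of general type for $n\geq23$ and uniruled for $n\leq22$.
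\end{corollary}

\subsection{Structure of the proof}

It suffices to treat a class of even lattices which we call reduced (\S\ref{ssec:reduced}). Let $\lambda$ be the Hodge class and $R$ the ramification divisor of $\DL\to\FL$. The canonical class of $\FL$ pulls back to $n\lambda-R$. We denote by $\V$ the volume of divisors, with no condition at the cusps, normalized by $\V(\lambda)=1$. The first assertion of Theorem \ref{main} is the combination of two estimates.

\begin{theorem}\label{cusp}
Let $L$ be reduced and $n\geq23$. If $\V(n\lambda-R)\geq5^n/2$, then $\FL$ is of general type.
\end{theorem}

\begin{theorem}\label{branch}
Let $L$ be reduced and $n\geq23$. Then $\V(n\lambda-R)\geq5^n/2$.
\end{theorem}

In \cite{Ma}, more than half of the weight $n$ is spent on a cusp form. Theorem \ref{cusp} avoids this loss. We prove it in \S\ref{sec:cusp} by counting the Fourier coefficients that have to vanish, as Tai \cite{Ta} did for $\mathcal{A}_g$.

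For Theorem \ref{branch} we start from the filtration by vanishing order along $R$ used in \cite{GHS2} and \cite{Ma}. The leading term along one mirror still vanishes along the other mirrors, and the Khovanskii--Teissier inequality turns this into a better estimate (\S\ref{sec:reflective}). That is enough when the degree of $R$ is less than about $1$. Otherwise $n\leq29$, and we let a meromorphic Borcherds product supply most of the vanishing. These products are constructed in \S\ref{sec:products}. Their poles have small degree and are removed by the same filtration. The resulting inequalities are evaluated in \S\ref{sec:computation}.

Tables \ref{tab:bessel} and \ref{tab:main} record numerical evaluations of explicit expressions in elementary functions and the Bessel function $J_9$. All parameters needed to repeat them are given.

\section{Convention and preliminaries}

Lattices are even of signature $(2,n)$ unless stated otherwise, and $n\geq23$ except in \S\ref{ssec:odd}. We put $k=n/2+1$ and $Q(v)=-(v,v)/2$. A \emph{root} is a lattice vector with $Q=1$. The group $A=L^\vee/L$ carries the $\Q/\Z$-valued form $Q$. Its $p$-part is $A_{(p)}$ and its $c$-torsion is $A[c]$. We write $d=|A|=d_2d_o$, with $d_2$ a power of $2$ and $d_o$ odd. Set
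\[
w_n=\frac{(2\pi)^k}{2\Gamma(k)},\qquad W=\frac{w_n}{\sqrt d},\qquad
\theta_n=\frac{w_{n-1}}{\sqrt2\,w_n}\Bigl(1+2(3/4)^{(n-1)/2}\Bigr).
\]
The first values are
{\small\[
\begin{array}{c|cccccccccc}
n&22&23&24&25&26&27&28&29&30&31\\\hline
w_n&47.421&34.673&24.830&17.429&12.001&8.1117&5.3859&3.5150&2.2560&1.4249\\
\theta_n&&1.0488&1.0597&1.0712&1.0833&1.0958&1.1088&1.1221&1.1357&
\end{array}
\]}%
For $n\geq23$ the sequence $w_n$ decreases, $w_{n-1}/w_n\geq1.367$, and $\theta_n\geq1.048$.

\subsection{Reduction of lattice}\label{ssec:reduced}

Let $B_p$ be the subgroup $\{\gamma\in A[p]\mid pQ(\gamma)=0\}$. We call $L$ \emph{reduced} if
\begin{enumerate}
\item $A_{(p)}$ is elementary for odd $p$, and $2A_{(2)}$ is trivial or is generated by an element of order $2$ with $Q=1/2$;
\item $|B_p|\leq p^k$ for all $p$.
\end{enumerate}
Then $[A_{(2)}:B_2]\leq4$, so that
\begin{equation}\label{torsion}
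|A[c]|\leq4c^k\quad\text{for all }c,\qquad |A[c]|\leq c^k\quad\text{for odd }c.
\end{equation}
By \cite{Ni}, a reduced lattice contains $2U$ and is unique in its genus. The next lemma is a variant of the classical reduction used in \cite[\S3.1]{Ma}.

\begin{lemma}
After scaling the form, every arithmetic subgroup $\Gamma$ of $\Or(V)$ is contained in $\Or(L)$ for a reduced lattice $L$.
\end{lemma}

\begin{proof}
Among all $\Gamma$-stable even lattices in all scalings of $V$, take one with minimal $d$. Then $A$ has no nonzero $\Gamma$-stable isotropic subgroup. If $A_{(p)}$ has exponent $p^j$, the subgroup $p^{j-1}A_{(p)}$ is isotropic for $j\geq2$ when $p$ is odd, and for $j\geq3$ when $p=2$. So these cases do not occur. On $2A_{(2)}$ the form $Q$ is then additive with values in $\frac12\Z/\Z$, hence injective. This is (1). The inverse image of $B_p$ in $L^\vee$, scaled by $p$, is even of discriminant $dp^{2k}/|B_p|^2$. This gives (2).
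\end{proof}

From now on $L$ is reduced. We fix a maximal even overlattice $L'$ of $L$, with discriminant form $A'$ of order $d'$. This form is anisotropic. By the classification of finite quadratic forms (see \cite{Ni}), $|A'_{(2)}|\leq8$, the length of $A'_{(2)}$ is congruent to $n$ modulo $2$, and $A'_{(p)}$ is elementary of length $\leq2$ for odd $p$. The possible orders $d'\leq11$ are as follows, with one form for each entry.
{\small\begin{equation}\label{smalld}
\begin{array}{c|ccccc}
n&23,29,31&24,28,32&25,27&26&30\\\hline
d'&4,6,8,10&3,4,7,8,11&2,4,6,10&1,5,8&4,5,8,9
\end{array}
\end{equation}}

\subsection{Degree and volume}

We work on $Y=\Gamma_0\backslash\DL$, where $\Gamma_0$ is a neat normal subgroup of finite index in $\Or(L)$ acting trivially on $A$. Divisors on $Y$ are identified with invariant divisors on $\DL$. Let $\bar Y$ be a smooth projective compactification dominating the Baily--Borel compactification. Then $\lambda$ is nef and big on $\bar Y$. For an $\R$-divisor class $D$ on $Y$ put
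\[
\deg D=\bar D\cdot\lambda^{n-1}/\lambda^n,\qquad \V(D)=\sup_{\bar D}\vol(\bar D)/\lambda^n,
\]
where $\bar D$ runs over the extensions of $D$ to $\bar Y$. The degree does not depend on $\bar D$. The divisor of a modular form of weight $\alpha$ has degree $\alpha$. Adding an effective divisor does not decrease $\V$.

For $\gamma\in A$ and $0<x\in Q(\gamma)+\Z$ we have the Heegner divisor
\[
Z(x,\gamma)=\frac12\sum_{v\in\gamma+L,\ Q(v)=x}v^\perp .
\]
Its degree is $-1/2$ times the corresponding coefficient of the Eisenstein series of weight $k$ with constant term $\e_0$ (\cite[Theorem I]{Ku}, \cite{BK}). That is,
\begin{equation}\label{degree}
\deg Z(x,\gamma)=\beta\,Wx^{n/2},\qquad |\beta-1|\leq\sum_{c\geq2}\varphi(c)c^{-k}|A[c]|^{1/2}.
\end{equation}
Here $\beta$ is the singular series. The estimate holds because a quadratic Gauss sum over $L/cL$ has absolute value at most $c^k|A[c]|^{1/2}$. For $II_{2,26}$ one finds $\deg Z(1,0)=12$, the weight of the Borcherds form $\Phi_{12}$. Put
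\[
\varepsilon=\min(1.03\cdot2^{-k}\sqrt d,\ 0.036),\qquad b=1.03\cdot2^{-k}w_n\leq0.0062 .
\]
Then $\varepsilon W\leq b$. By \eqref{torsion} we have $|\beta-1|\leq\varepsilon$, both for $L$ and for $L'$.

A hyperplane $H=v^\perp$ is the domain of the lattice $K=v^\perp\cap L$. We write $D|_H$ for the pullback of a class $D$ to the corresponding modular variety of dimension $n-1$.

\begin{lemma}\label{restriction}
Let $v$ be primitive in $L^\vee$, with $Q(v)=x>0$, and let $H=v^\perp$. Then
\[
\deg\bigl(Z(x',\gamma)|_H\bigr)=-\operatorname{mult}_HZ(x',\gamma)+\frac{w_{n-1}}{\sqrt{2xd}}\sum_{j\in(v,\gamma)+\Z}\beta_j\Bigl(x'-\frac{j^2}{4x}\Bigr)_+^{(n-1)/2}
\]
with $|\beta_j-1|\leq2\varepsilon$.
\end{lemma}

\begin{proof}
The normal bundle of $H$ has class $-\lambda$. The vectors $u\in\gamma+L$ with $(u,v)=j$ project bijectively onto a coset of $K$ in $K^\vee$, and the projection lowers $Q$ by $j^2/4x$. The discriminant of $K$ is $2xd$. Comparing the kernels of the Gram matrices modulo $c$ gives $|A_K[c]|\leq c|A[c]|$. Now apply \eqref{degree} to $K$.
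\end{proof}

\subsection{The branch divisor}

By \cite[Corollary 2.13]{GHS1}, $R$ is the sum of the \emph{mirrors} $r^\perp$, where $r\in L$ is primitive, $e=Q(r)>0$ and $r/e\in L^\vee$. The class of $r/e$ has order $e$ and $Q=1/e$. Condition (1) therefore forces $e$ to be squarefree. We write
\[
R=\sum_eR_e=R_1+R_*,\qquad R_1=Z(1,0),\qquad R_e\leq\sum_{\gamma\in A[e]}Z(1/e,\gamma).
\]
Put
\[
g=\frac{w_{n-1}}{w_n}(W-2b)_+,\qquad w'=\theta_n(W-2b)_+ .
\]
Lemma \ref{restriction} gives
\begin{align}
\deg(R_1|_H)&\geq g/\sqrt{2Q(v)}-\operatorname{mult}_HR_1&&\text{for }H=v^\perp,\ v\in L^\vee,\label{gain}\\
\deg(R_1|_H)&\geq w'-1&&\text{for }H\subset R_1.\label{selfgain}
\end{align}
For \eqref{gain} use the term $j=0$. For \eqref{selfgain} use $j=0,\pm1$ if the root is primitive in $L^\vee$, and \eqref{gain} with $Q(v)=1/4$ if it is not.

\begin{lemma}\label{wstar}
Let $w_*=\deg R_*$. Put $\xi=1$ for even $n$ and $\xi=1/2$ for odd $n$. Then $w_*\leq0.29$ and
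\[
w_*\leq(1+\varepsilon)w_n\Bigl(2^{-k}\bigl(\xi\sqrt d/d_o+d_o^{-1/2}\bigr)+1.01\cdot3^{-n/2}\sqrt d\Bigr).
\]
If $n=23$ and $d$ is a power of $4$, then $w_*\leq(1+\varepsilon)2^{-k-1}w_n\sqrt d$.
\end{lemma}

\begin{proof}
Let $N_2$ be the number of $\gamma\in B_2$ with $Q(\gamma)=1/2$. The Gauss sum of $B_2$ equals $|B_2|-2N_2$, and its square is at most $|B_2||B_2\cap B_2^\perp|\leq d_2$. For odd $n$, Milgram's formula shows that $B_2\neq A_{(2)}$. Hence $N_2\leq(|B_2|+\sqrt{d_2})/2$ and $|B_2|\leq\xi d_2$. The displayed bound follows from \eqref{degree}, using $|A[e]|\leq d$ for $e\geq3$.

Since $|B_2|\leq2^{[k]}$, we have $w_n2^{-n/2}N_2/\sqrt{d_2}\leq0.278$. This gives $w_*\leq0.29$ when $d_o=1$. If $d_o>1$, then
\[
\prod_{p\mid d_o}\bigl(|A_{(p)}|^{-1/2}+p^{-n/2}|A_{(p)}|^{1/2}\bigr)\leq0.58 .
\]
So the even $e$ contribute at most $0.162(1+\varepsilon)$. The odd $e\geq3$ contribute at most $(1+\varepsilon)w_n\sum e^{1-k/2}\leq0.1177(1+\varepsilon)$.

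In the last case $A'\simeq\Z/4$, so $2A\neq0$. Translation by the generator of $2A$ exchanges the values $0$ and $1/2$ on $B_2$. Thus $N_2=|B_2|/2\leq d/4$.
\end{proof}

\section{Cusp obstruction}\label{sec:cusp}

In this section we prove Theorem \ref{cusp}. For $n\geq9$, the variety $\FL$ has a projective toroidal compactification with canonical singularities and with no branch divisor in the boundary (\cite[\S2]{GHS1}, \cite[Appendix]{Ma}). Bigness of its canonical divisor can be tested on the finite cover defined by $\Gamma_0$.

For divisible $N$, the sections of $N$ times the pulled back canonical divisor are the $\Gamma_0$-modular forms of weight $nN$ with two properties. They vanish to order $N$ along $R$. Also, their Fourier coefficients at each $0$-dimensional cusp satisfy
\begin{equation}\label{cuspcond}
c(m)=0\quad\text{if }(m,v)<N,
\end{equation}
where $v$ runs over the generators of the rays of the fan, taken primitive in the translation lattice of $\Or(L)$. We shall show that \eqref{cuspcond} amounts to at most
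\[
(C_0+C_1+o(1))\,\lambda^nN^n/n!
\]
linear conditions, with $C_0+C_1<5^n/2$. This proves the theorem.

\subsection{Mean values}

Let $l\in L$ be primitive isotropic and $M_l=(l^\perp\cap L)/\Z l$. Let $\mathbf{x}+i\mathbf{y}$ be the tube domain coordinate given by $(\omega,l)=1$. The volume form $c_1(\lambda)^n/n!$ is
\[
(2\pi(\mathbf{y},\mathbf{y}))^{-n}d\mathbf{x}\,d\mathbf{y},
\]
and its integral over $Y$ is $\lambda^n/n!$ by \cite{Mu}. Write $u_z$ for the projection of a vector $u$ to the positive plane $z\in\DL$. Then $|l_z|^2=(\mathbf{y},\mathbf{y})^{-1}$.

We use Siegel's mean value formula \cite{We}. Consider linearly independent $r$-tuples with zero Gram matrix, $r\leq2$, in an ${\rm O}(A)$-stable union of cosets of $L^r$. The mean over $Y$ of the number of those whose projections lie in a given region is the singular integral times the sum of the singular series of the cosets. We need two cases.

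(a) For isotropic vectors with $|u_z|^2<\rho$, each coset contributes at most $1.04\cdot2W(\rho/2)^{n/2}$.

(b) For pairs modulo ${\rm GL}_2(\Z)$ whose projections span a parallelogram of area $<\rho$, each pair of cosets contributes at most
\[
\frac{1.4}{d}\cdot\frac{2\zeta(2)(2\pi\rho)^{n-1}}{(n-1)!}.
\]
To check (b), note that pairs in $\R^n$ with a prescribed Gram matrix of determinant $s^2$ have density $2(2\pi)^{n-1}s^{n-3}/(n-2)!$. Pairs in $\R^2$ of area $<s$, modulo ${\rm GL}_2(\Z)$, have measure $\zeta(2)s^2/2$. The singular series has fewer than $c^3$ terms of denominator $c\geq2$, each bounded by $c^{-k}|A[c]|^{1/2}\leq2c^{-k/2}$. So it is less than $1.4$.

\subsection{Interior rays}

Let $(l,L)=e\Z$, and let $v$ generate an interior ray. The Eichler transvection attached to $(l,v)$ preserves $L$, which implies $v\in M_l^\vee$ and $ev\in M_l$. Hence $(v,v)\geq s_e$, where $s_1=2$ and $s_e=1/e$ for $e\geq2$. The indices in \eqref{cuspcond} thus satisfy $(m,m)<N^2/s_e$.

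Let $c_0$ be the covolume of the translation lattice of $\Gamma_0$. Let $h_0$ be the hyperbolic covolume of the image in ${\rm O}(M_l)$ of the stabilizer of $l$. We need only one condition for each orbit of $m$. There are finitely many orbits of rays, and the pairing of a fixed rational vector of the closed cone with the generators of interior rays is bounded below. So, in a rational polyhedral fundamental domain, the relevant indices lie in the $N$-th dilate of a bounded region. Their number is at most
\[
(1+o(1))\,c_0h_0(N^2/s_e)^{n/2}/n .
\]
The region $|l_z|^2<1$, modulo the stabilizer, has volume $c_0h_0(2\pi)^{-n}/n$. We sum over the cusps by unfolding, and apply (a) to $l/e$, whose class lies in $A[e]$. By \eqref{torsion} we may take
\[
C_0=1.04\,w_n\pi^n\Bigl(1+2^k\sum_{e\geq2}e^{1-k/2}\Bigr).
\]

\subsection{Isotropic rays}

These correspond to primitive isotropic sublattices $J=\Z l_1+\Z l_2$. Let $e$ be the largest integer with $J/e\subset L^\vee$. At the cusp $l_1$ use Siegel domain coordinates $(\tau,\mathbf{z},\tau')$, where $\tau'$ is the coefficient of $l_2$. Write $(\mathbf{y},\mathbf{y})=2h\operatorname{Im}\tau$. The projections of $l_1,l_2$ span the area $1/(2h)$. The translations of $\tau'$ in $\Or(L)$ form $e^{-1}\Z$. Hence \eqref{cuspcond} asks for the vanishing of the Fourier--Jacobi coefficients of index $j<eN$.

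Let $u_0\Z$ be the translations of $\tau'$ in $\Gamma_0$. Let $h_1$ be the hyperbolic area of the boundary curve, and $c_1(\operatorname{Im}\tau)^{n-2}$ the covolume of the period lattice of $\mathbf{z}$. By theta decomposition, the coefficient of index $j>0$ is a vector-valued modular form of rank $c_1j^{n-2}$ and weight less than $nN$. By the valence formula it lies in a space of dimension at most $c_1j^{n-2}(nNh_1/4\pi+O(1))$. Summing over $j\in u_0^{-1}\Z$ gives
\[
(1+o(1))\,u_0c_1h_1\frac{nN}{4\pi}\cdot\frac{(eN)^{n-1}}{n-1}
\]
conditions. The region $h>1$, modulo the stabilizer, has volume $u_0c_1h_1(4\pi)^{-n}/(n-1)$. We apply (b) to $(l_1/e,l_2/e)$ with $\rho=1/(2e^2)$, and use $|A[e]|^2/d\leq4e^k$. This gives
\[
C_1=1.4\cdot2\zeta(2)\,n\,\frac{(4\pi^2)^{n-1}}{(n-1)!}\Bigl(\frac1d+4\sum_{e\geq2}e^{2-n/2}\Bigr).
\]

For $n=23$ we have $d\geq4$, so $C_0<0.15\cdot5^n$ and $C_1<0.27\cdot5^n$. For $n=24$ and any $d$ we have $C_0<0.09\cdot5^n$ and $C_1<0.38\cdot5^n$, and both ratios decrease with $n$. Theorem \ref{cusp} follows. \qed

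\section{Construction of Borcherds products}\label{sec:products}

In this section Heegner divisors are those of $L'$. By a \emph{relation of weight $\alpha$ with pole bound $\mu$} we mean an $\R$-linear equivalence
\begin{equation}\label{relation}
\alpha\lambda\sim R_1-P+(\text{effective}),\qquad P=\sum_{0\neq\gamma\in A'}\mu(x_\gamma)Z(x_\gamma,\gamma).
\end{equation}
Here $x_\gamma\in(0,1)$ represents $Q(\gamma)$, and $\mu\geq0$ is a function vanishing on $[1,\infty)$. The weight of a relation can always be increased.

Let $f=\sum c(m,\gamma)q^m\e_\gamma$ be a weakly holomorphic form of weight $1-n/2$ for the Weil representation of $L'$. By Borcherds \cite[Theorem 13.3]{Bo},
\[
\tfrac12c(0,0)\lambda\sim\sum_{x>0,\,\gamma}c(-x,\gamma)Z(x,\gamma).
\]
These forms have a basis with integral coefficients \cite{Mc}, so the same holds for the real parts of the coefficients of any $f$. Roots of $L$ are roots of $L'$. Hence $f$ gives a relation if $c(-1,0)=1$ and $c(-x,\gamma)\geq-\mu(x)$ for all other $x>0$ and $\gamma$.

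\subsection{Pullback of $\Phi_{12}$}

\begin{lemma}\label{phi12}
There is a relation with $\mu=0$ in the following cases.
\begin{enumerate}
\item $n=23$, with $\alpha=18$; if $d'\neq4$, with $\alpha=16$.
\item $n=24$ and either $d'<27$ or $d_o\leq5$, with $\alpha=15$.
\item $n=25$ and $d'\leq6$, with $\alpha=13$.
\item $n=26$ and $d'=1$, with $\alpha=12$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $L'_\Q$ embeds in $II_{2,26}\otimes\Q$. Maximal even lattices in the latter space are unimodular, so $L'$ embeds primitively in $II_{2,26}$. The quasi-pullback of $\Phi_{12}$ \cite{BKPS} gives a relation whose weight is $12$ plus the number of positive roots of the complement. In ranks $1,2,3$ this number is at most $1,3,4$, except for the lattice $A_3$, where it is $6$ and $d'=4$.

It remains to find the embedding. In codimension $3$ it exists by Hasse--Minkowski. In (3) we glue with a lattice of rank one, using \eqref{smalld}. In (2) we need a binary form with prescribed invariants. By \cite[IV, Proposition 7]{Se} it exists unless $-d'$ is a square in $\Q_p$ for some $p\mid d'$. If $p=2$, this forces $d'/4\equiv7\bmod8$. If $p$ is odd, then $A'_{(p)}$ has order $p^2$ and signature $4$, so $d'/p^2\geq3$. Either way $d'\geq27$ and $d_o\geq7$.
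\end{proof}

\subsection{Small discriminant}

The following are the theta decompositions of weak Jacobi forms of weight $0$ for five positive definite lattices. Each component is given modulo terms of exponent $>1$.
\begin{align*}
A_1:&\quad(1+\tfrac{54}5q)\e_0+\tfrac1{10}q^{-1/4}(1-64q)\e_1,\\
\langle4\rangle:&\quad(1+4q)\e_0+\tfrac14q^{-1/8}(1-q)(\e_1+\e_{-1})-2q^{1/2}\e_2,\\
\langle6\rangle:&\quad(1+2q)\e_0+\tfrac12q^{-1/12}(1+2q)(\e_1+\e_{-1})-q^{2/3}(\e_2+\e_{-2})-q^{1/4}\e_3,\\
A_2:&\quad(1+21q)\e_0+\tfrac1{18}q^{-1/3}(1-82q)(\e_1+\e_{-1}),\\
A_3:&\quad(1+24q)\e_0+\tfrac1{16}q^{-3/8}(1-3q)(\e_1+\e_{-1})-6q^{1/2}\e_2.
\end{align*}
Up to scalars, the first three are $\phi_{0,1},\phi_{0,2},\phi_{0,3}$ of \cite{GN}. The last is
\[
\sum_{j=2}^4\prod_{i=1}^3\vartheta_j(\tau,z_i)/\vartheta_j(\tau,0)
\]
for $A_3=D_3$, and the fourth is its restriction to $z_1+z_2+z_3=0$.

We take tensor products and divide by $\eta^{24}$. This gives relations for $L'=II_{2,26}\oplus K(-1)$, listed in Table \ref{tab:small}.

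\begin{table}[ht]
\caption{}\label{tab:small}
{\small$\begin{array}{ccccl}
n&d'&K&\alpha&(x,\ \text{number of }\gamma\text{ with }x_\gamma=x,\ \mu(x))\\\hline
27&2&A_1&17.4&(1/4,1,4)\\
27&4&\langle4\rangle&14&(1/2,1,2)\\
27&6&\langle6\rangle&13&(1/3,2,1),\ (3/4,1,1)\\
28&3&A_2&22.5&(1/3,2,29/9)\\
28&4&2A_1&22.8&(1/4,2,2.92),\ (1/2,1,1.04)\\
28&8&A_1\oplus\langle4\rangle&19.4&(1/4,1,3.6),\ (3/8,2,1.025),\ (1/2,1,2),\ (3/4,1,0.2)\\
29&4&A_3&24&(1/2,1,6)\\
29&6&A_1\oplus A_2&27.9&(1/4,1,1.9),\ (1/3,2,118/45),\ (7/12,2,61/90)\\
29&8&3A_1&28.2&(1/4,3,1.84),\ (1/2,3,0.932),\ (3/4,1,0.168)\\\hline
26&5&&17.5&(1/5,2,4)\\
26&8&&17.4&(1/8,2,4),\ (1/4,1,4)
\end{array}$}
\end{table}

The last two lines come from the first, which in full reads
\[
17.4\lambda\sim Z(1,0)+\tfrac1{10}Z(5/4,1)-4Z(1/4,1).
\]
We restrict it, as in Lemma \ref{restriction}, to $v^\perp$ for a primitive dual vector with $Q(v)=5/4$ or $2$.

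\subsection{Large discriminant}

\begin{proposition}\label{poincare}
Put $h=(\sqrt d+2.01)^{-1}$. In the following cases there is a relation with the indicated weight and pole bound.
{\small\[
\begin{array}{clll}
n&d'&\alpha&\mu(x)\\\hline
24&\geq27&21-12.8h&\min(2,\ 13(0.28-x)_+)\\
25&\geq10&21.5-10h&\min(3.6,\ 14(0.43-x)_+)\\
26&\geq12&22-10.4h&\min(3.8,\ 13(0.53-x)_+)\\
27&\geq10&23,\text{ and }21.7\text{ if }d'<24&\min(3.4,\ 9.6(0.65-x)_+)\\
28&\geq7,\ \neq8&24.5,\text{ and }23.2\text{ if }d'\text{ is odd}&\min(3.2,\ 9(0.73-x)_+)
\end{array}
\]}
\end{proposition}

\begin{proof}
Put $X=(n+18)/24$ and $y_0=X-1$, so that $0<y_0<1$. Let $\rho$ be the Weil representation of $L'$ twisted by the multiplier of $\eta^{24X}$. Let $\mathcal P$ be the Poincar\'e series of weight $10$ and type $\rho$ attached to $q^{y_0}\e_0$. We shall use $\mathcal P/\eta^{24X}$, which has weight $1-n/2$.

By Petersson's formula, the coefficient of $q^y\e_\gamma$ in $\mathcal P-q^{y_0}\e_0$ is
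\[
2\pi(y/y_0)^{9/2}\sum_{c\geq1}\frac{K_c}{c}J_9\bigl(4\pi\sqrt{y_0y}/c\bigr).
\]
Here $K_c$ is a sum of $\varphi(c)$ matrix coefficients of $\rho$, multiplied by roots of unity. Each is a normalized Gauss sum of absolute value at most $(|A'[c]|/d')^{1/2}$; see \cite{St}. The inversion formula is
\[
\mathcal P_\gamma(-1/\tau)=(\tau/i)^{10}d'^{-1/2}\sum_\delta e^{-2\pi i(\gamma,\delta)}\mathcal P_\delta(\tau).
\]
Hence $K_1=+d'^{-1/2}$ for every $\gamma$. This uniform sign is what controls the principal part.

Choose $\sigma\geq|A'[2]|^{1/2}/2$. By \S\ref{ssec:reduced} we can take $\sigma=1$ for even $n$, and $\sigma=1/2$ if $d'$ is odd. For $n=25,27$ we can take $\sigma=\sqrt2$, and $\sigma=1/\sqrt2$ if $d'<24$. For $c\geq3$ we have $\varphi(c)|A'[c]|^{1/2}/c\leq c-1$. So the terms with $c\geq2$ add up to at most $d'^{-1/2}E(4\pi\sqrt{y_0y})$ in absolute value, where
\[
E(z)=\sigma|J_9(z/2)|+\sum_{c\geq3}(c-1)|J_9(z/c)|.
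\]
The coefficient $\nu$ of $q^{y_0}\e_0$ in $\mathcal P$ lies between the two numbers $1+2\pi d'^{-1/2}(J_9\pm E)(4\pi y_0)$, which exceed $1$. Put $f=\mathcal P/(\nu\eta^{24X})$ and $\kappa=2\pi/(\nu\sqrt{d'})$.

We have $\eta^{-24X}=q^{-X}(1+24Xq+\cdots)$ with $X<2$. Hence the principal part of the $\e_0$-component of $f$ is $q^{-1}$. For $\gamma\neq0$ the real parts of the coefficients satisfy
\[
-c(-x,\gamma)\leq\kappa\,p(x),\qquad \tfrac12c(0,0)\leq12X+\kappa u,
\]
where
\begin{align*}
p(x)&=-T(X-x)-24X\,T(X-1-x),\\
T(y)&=(y/y_0)^{9/2}(J_9-E)(4\pi\sqrt{y_0y})\quad(y>0),\qquad T(y)=0\quad(y\leq0),\\
u&=\tfrac12(X/y_0)^{9/2}(J_9+E)(4\pi\sqrt{y_0X}).
\end{align*}
The function $p$ and the number $u$ depend only on $(n,\sigma)$. Table \ref{tab:bessel} gives upper bounds for $\kappa$ and $u$, and approximate values of $p_+$.

\begin{table}[ht]
\caption{}\label{tab:bessel}
{\small$\begin{array}{ccc|cr|ccccc|c}
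n&\sigma&d'\geq&\kappa\leq&u\leq&x=1/4&1/3&2/5&1/2&3/5&\max p\\\hline
24&1&27&0.94&-2.04&0.3&0&0&0&0&1.9\\
25&1/\sqrt2&10&1.27&-2.80&1.7&0.7&0&0&0&2.3\\
25&\sqrt2&24&0.95&-1.60&2.5&1.2&0.3&0&0&3.7\\
26&1&12&1.18&-1.66&2.9&2.1&1.3&0.2&0&3.1\\
27&1/\sqrt2&10&1.25&-0.98&2.4&2.3&1.8&0.9&0.1&2.5\\
27&\sqrt2&24&0.94&0.45&3.5&3.0&2.3&1.2&0.3&3.5\\
28&1/2&7&1.45&0.10&1.3&2.0&1.9&1.3&0.6&2.0\\
28&1&12&1.23&1.16&2.1&2.5&2.3&1.5&0.7&2.5
\end{array}$}
\end{table}

In each of the eight cases, evaluating the one-variable function $p$ gives $\kappa p(x)\leq\mu(x)$ on $0<x<X$. When $u<0$ we also have $\nu\leq1+2.01/\sqrt{d'}$, so that $\kappa\geq2\pi h$. The stated weights follow.
\end{proof}

\section{Reflective obstruction}\label{sec:reflective}

\begin{lemma}\label{KT}
Let $D$ be a divisor class on $Y$, and let $T=\sum m_HH$ be an effective $\R$-divisor whose components are images of hyperplanes. Then $\V(D)\leq(\deg D)_+^n$, and
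\[
\V(D)-\V(D-T)\leq n\sum_Hm_H\deg H\int_0^1\V\bigl((D-uT)|_H\bigr)\,du .
\]
\end{lemma}

\begin{proof}
For a nef divisor the first inequality is that of Khovanskii and Teissier. It extends to big divisors by Fujita approximation (\cite[\S1.6, \S11.4]{La}), and other divisors have volume zero.

By \cite[Theorem A, Corollary C]{BFJ}, the volume is $C^1$ on the big cone of $\bar Y$. Its derivative in the direction of a prime divisor is $n$ times the restricted volume, which is at most the volume of the restriction. The volume is continuous and vanishes outside the big cone. Integrating along $\bar D-u\bar T$ gives the second inequality.
\end{proof}

Suppose that we are given a relation \eqref{relation} with $\alpha<n$, and a number $0\leq t\leq1$. For $t=1$ no relation is needed. Put
\begin{gather*}
a=n-(1-t)\alpha,\qquad m(x)=(1-t)\sum_{j\geq1}\mu(j^2x),\\
G(m,s)=\Bigl(1+\frac{m-s}a\Bigr)_+^n-\Bigl(1-\frac sa\Bigr)_+^n .
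\end{gather*}
The function $G$ increases in $m$ and decreases in $s$. For $0\neq\gamma\in A'$ let $\iota_\gamma=1$ if $x_\gamma\leq1/4$, or if $e\gamma=0$ and $x_\gamma=1/e$ for some $e\in\{2,3\}$. Let $\iota_\gamma=0$ otherwise. Define
\begin{align*}
I&=n(W+b)\int_0^{t/a}\bigl(1-(w'-1)u\bigr)_+^{n-1}du,\\
M&=w_*\,G(1,tg),\\
\Pi&=(1+\varepsilon)\frac{w_n}{\sqrt{d'}}\sum_{m(x_\gamma)>0}x_\gamma^{n/2}\,G\Bigl(m(x_\gamma)+\iota_\gamma,\frac{tg}{\sqrt{2x_\gamma}}\Bigr)+\Pi_0 .
\end{align*}
Here, with $m^*=\sup_{x>1/4}m(x)$,
\[
\Pi_0=1.25\,w_n\sqrt d\,\Bigl[6^{-n/2}\Bigl(1+\frac{m^*+1}a\Bigr)^n+3^{-n/2}\Bigl(1+\frac{m(3/4)+1}a\Bigr)^n\Bigr].
\]
The first summand is omitted if $m^*=0$, and the second if $m(3/4)=0$.

\begin{proposition}\label{volume}
We have $\V(n\lambda-R)\geq(1-I-M-\Pi)\,a^n$.
\end{proposition}

\begin{proof}
Let $T=(1-t)P+R_*$. By \eqref{relation}, $n\lambda-R$ is equivalent to the sum of $a\lambda-tR_1-T$ and an effective divisor. We apply Lemma \ref{KT} twice.

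First we subtract $tR_1$ from $a\lambda$. We have $\deg R_1\leq W+b$, so by \eqref{selfgain} the loss of volume is at most $Ia^n$.

Next we subtract $T$. Let $H=v^\perp$, $v\in L^\vee$, be a component of multiplicity $m_H$. Then $\deg(T|_H)\geq-m_H$. By \eqref{gain}, the loss due to $H$ is at most
\[
a^n\deg H\cdot G\bigl((1-t)\operatorname{mult}_HP+\operatorname{mult}_HR,\ tg/\sqrt{2Q(v)}\bigr).
\]
For $H\subset R_*$ we can take $Q(v)\leq1/2$. So the components outside $P$ cost at most $Ma^n$.

For $H\subset P$ take $v$ primitive in $L'^\vee$, with class $\gamma$. Then $Q(v)=x_\gamma$ and $(1-t)\operatorname{mult}_HP\leq m(x_\gamma)$. By \eqref{degree} for $L'$, the sum in $\Pi$ accounts for these components, except when $H$ is a mirror and $\iota_\gamma=0$.

In that case write $H=r^\perp\subset R_e$. We have $v=\pm r/i$ with $i\mid2e$, and $x_\gamma=e/i^2\in(1/4,1)$. Since $\iota_\gamma=0$, either $e\geq6$, or $e=3$ and $x_\gamma=3/4$. As $\deg R_e\leq(1+\varepsilon)w_n\sqrt d\,e^{-n/2}$, these components cost at most $\Pi_0a^n$.
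\end{proof}

\section{Effective computation}\label{sec:computation}

By Proposition \ref{volume}, Theorem \ref{branch} holds for $L$ if we find a relation and a value of $t$ with
\begin{equation}\label{goal}
(1-I-M-\Pi)(a/5)^n\geq1/2 .
\end{equation}
This succeeds for all reduced lattices but one, which is treated in \S\ref{ssec:last}.

\subsection{The case $W\leq0.78$}

Take $t=1$, so that $a=n$ and $\Pi=0$. Lemma \ref{wstar} gives $w_*\leq\min(0.29,\,0.114/W)$. With $\psi(u)=(\exp u-1)/u$ we obtain, for all $n\geq23$,
\begin{align*}
I&\leq(W+0.0062)\,\psi\bigl(1-1.048(W-0.0124)\bigr),\\
M&\leq1.72\min(0.29,\,0.114/W)\exp\bigl(-1.3(W-0.0124)_+\bigr).
\end{align*}
The first bound increases with $W$ and the second decreases. Divide the range at $W=0.3$, $0.48$, $0.62$, $0.72$. On each interval the endpoint values give $I+M\leq0.98$, which proves \eqref{goal}. By \eqref{smalld} this covers every $n\geq31$.

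\subsection{The case $W>0.78$}

Table \ref{tab:main} lists a weight $\alpha$, a choice of $t$, and the resulting upper bounds for $I$, $M$, $\Pi$. The third column names the relation: $\Phi$ for Lemma \ref{phi12}, J for Table \ref{tab:small}, and P for Proposition \ref{poincare}. An interval denotes a range of $W$. Every line satisfies \eqref{goal}.

\begin{table}[p]
\caption{}\label{tab:main}
{\footnotesize$\begin{array}{c|l|c|ll|lll}
n&\text{case}&&\alpha&t&I&M&\Pi\\\hline
23&d'\neq4,\ d\leq128&\Phi&16&0&0&.86&0\\
&d=4&\Phi&18&0&0&.40&0\\
&d=16&\Phi&18&.04&.80&.10&0\\
&d=64&\Phi&18&.09&.84&.12&0\\
&d=256&\Phi&18&.17&.80&.19&0\\
&d=512&\Phi&16&.2&.62&.25&0\\
&d=1024&\Phi&18&.4&.79&.18&0\\
&d_o\geq3,\ [0.78,1.2]&\Phi&18&.35&.80&.17&0\\
&d_o\geq3,\ [1.2,1.7]&\Phi&18&.22&.79&.17&0\\
&d_o\geq3,\ [1.7,2.4]&\Phi&18&.15&.80&.17&0\\
&d_o\geq3,\ [2.4,3.6]&\Phi&18&.09&.77&.20&0\\
&d_o\geq3,\ [3.6,5.8]&\Phi&18&.055&.77&.20&0\\\hline
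24&d'<27\text{ or }d_o\leq5&\Phi&15&0&0&.85&0\\
&\text{otherwise},\ [0.78,1.3]&\rm P&20.63&.3&.87&.08&.01\\
&\text{otherwise},\ [1.3,2.1]&\rm P&20.40&.15&.85&.13&.01\\
&\text{otherwise},\ [2.1,3.2]&\rm P&20.08&.09&.81&.13&.01\\
&\text{otherwise},\ [3.2,4.8]&\rm P&19.69&.06&.79&.10&.01\\\hline
25&d'\leq6&\Phi&13&0&0&.13&0\\
&d'\geq10,\ [0.78,1.3]&\rm P&21.09&.3&.84&.04&.01\\
&d'\geq10,\ [1.3,2.2]&\rm P&20.86&.17&.87&.04&.03\\
&d'\geq10,\ [2.2,3.5]&\rm P&20.50&.1&.85&.04&.06\\
&d'\geq10,\ [3.5,5.52]&\rm P&20.07&.06&.80&.04&.08\\\hline
26&d'=1&\Phi&12&0&0&.07&0\\
&d'=5,8&\rm J&17.5&0&0&.21&.02\\
&d'\geq12,\ [0.78,1.3]&\rm P&21.41&.3&.81&.02&.03\\
&d'\geq12,\ [1.3,2.1]&\rm P&21.08&.18&.83&.02&.06\\
&d'\geq12,\ [2.1,3.47]&\rm P&20.66&.11&.83&.02&.12\\\hline
27&W\leq1.06&&&1&.983&.002&0\\
&d'=2&\rm J&17.4&0&0&.04&.01\\
&d'=4&\rm J&14&0&0&.02&.10\\
&d'=6&\rm J&13&0&0&.02&.38\\
&d'\geq10,\ [1.06,1.35]&\rm P&23&.3&.86&.01&.06\\
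&d'\geq10,\ [1.35,1.7]&\rm P&23&.24&.89&.01&.07\\
&d'\geq10,\ [1.7,2.57]&\rm P&21.7&.16&.85&.01&.10\\\hline
28&d\geq24&&&1&.992&.001&0\\
&d'=3,\ d=3,12&\rm J&22.5&.1&.76&.02&.07\\
&d'=4,\ d=4,16&\rm J&22.8&.1&.73&.02&.07\\
&d=d'=8&\rm J&19.4&0&0&.02&.55\\
&d=d'=7&\rm P&23.2&.2&.87&.01&.05\\
&d=d'=11,15,19,23&\rm P&23.2&.25&.85&.01&.09\\
&d=d'=12&\rm P&24.5&.27&.91&.003&.07\\
&d=d'=20&\rm P&24.5&.35&.87&.01&.05\\\hline
29&d\geq10&&&1&.989&.001&0\\
&d=6&\rm J&27.9&.17&.954&.004&.027\\
&d=8&\rm J&28.2&.25&.968&.002&.015\\\hline
30&d\geq4&&&1&.988&.001&0
\end{array}$}
\end{table}

The entries are obtained as follows. Differentiation under the integral sign shows that $I$ increases with $W$ as long as $\theta_n(W+b)nt/a\leq2$. This holds in every line, so $I$ is evaluated at the largest $W$. The bounds for $\alpha$, $M$ and $\Pi$ are evaluated at the smallest $W$. For $w_*$ we use Lemma \ref{wstar} with the least possible $d_o$. In the P-lines we have $d_o\geq7$ for $n=24$, and $d_o\geq3$ otherwise. In the first line for $n=24$, note that $d_o=1$ implies $d\leq512$.

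In the J-lines the sum in $\Pi$ is read off from Table \ref{tab:small}. In the P-lines put
\[
F(x,\iota)=x^{n/2}G\bigl(m(x)+\iota,\,tg/\sqrt{2x}\bigr)
\]
if $m(x)>0$, and $F(x,\iota)=0$ otherwise. We use
\[
\frac{\Pi-\Pi_0}{1+\varepsilon}\leq w_n\sqrt d\,\sup_xF(x,\mathbf 1_{x\leq1/4})+\frac{w_n}{\sqrt{d'}}\bigl(N_2'F(1/2,1)+4F(1/3,1)\bigr).
\]
Here $N_2'$ counts the elements of $A'[2]$ with $Q=1/2$. By anisotropy $N_2'\leq3$, and at most $4$ elements of $A'[3]$ have $Q=1/3$. Moreover $N_2'=0$ for odd $d'$, and $N_2'\leq1$ for $n=27$, $d'<24$. The term $\Pi_0$ is below $0.002$ throughout.

By \S\ref{ssec:reduced}, the table covers all cases except $n=29$, $d=4$. Two points deserve mention. For $n=23$, if $d_o\geq3$ and $W>5.8$, then $d<36$ and so $d'\neq4$. For $n=28$, the anisotropic forms of order less than $24$ have order $3,4,7,8,11,12,15,19,20$ or $23$.

\subsection{The case $n=29$, $d=4$}\label{ssec:last}

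Here $L=II_{2,26}\oplus A_3(-1)$ and $W=1.7575$. We have $\alpha=24$ and $P=6R_*$, and $\deg R_*\leq7.59\cdot10^{-5}$. Take $t=0.43$, so that $a=15.32$. The second step in the proof of Proposition \ref{volume} loses at most
\begin{equation}\label{last}
7.59\cdot10^{-5}\,G(4.42,\,1.157)\,a^{29}<0.021\,a^{29}.
\end{equation}
We sharpen the first step by applying Lemma \ref{KT} once more, on the mirror itself.

The complement $K$ of a root has signature $(2,28)$ and an anisotropic discriminant form of order $8$. By \eqref{smalld} this form has orthogonal generators $\gamma_1,\gamma_2$ with $Q=1/8$ and $1/4$. In terms of Heegner divisors of $K$, the restriction of $R_1$ is
\[
R'=Z(1,0)+2Z(3/4,\,2\gamma_1+\gamma_2)-\lambda .
\]
Consider the reduced divisors
\[
E_1=2Z(9/8,\gamma_1)-2Z(1/8,\gamma_1),\qquad E_2=Z(5/4,\gamma_2),
\]
whose components are defined by primitive dual vectors with $Q=9/8$ and $5/4$. Formula \eqref{degree} and Lemma \ref{restriction} give the following values when all singular series are replaced by $1$. Here $H$ is any component of $E_i$.
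\[
\begin{array}{c|cccc}
i&\deg E_i&\deg(E_1|_H)&\deg(E_2|_H)&\deg(R'|_H)\\\hline
1&19.810&18.810&44.418&1.0962\\
2&43.297&20.323&41.696&1.0510
\end{array}
\]
The singular series differ from $1$ by less than $2\cdot10^{-4}$.

Put $E=2E_1+E_2$. For any class $D$ on the mirror, $D-sE$ has volume zero when $s$ is large. Lemma \ref{KT} with $T=sE$ therefore gives
\[
\V(D)\leq\sum_{H\subset E}\frac{\operatorname{mult}_HE\cdot\deg H}{\deg(E|_H)}\,\bigl(\deg D|_H\bigr)_+^{28}.
\]
For $0\leq u\leq t$ we obtain
\[
\V(a\lambda-uR')\leq0.4832\,(a-1.095u)^{28}+0.5260\,(a-1.05u)^{28}.
\]
So the first step loses at most $a^{29}$ times
\[
1.7576\Bigl[\frac{0.4832}{1.095}\Bigl(1-\bigl(1-\tfrac{1.095t}a\bigr)^{29}\Bigr)+\frac{0.5260}{1.05}\Bigl(1-\bigl(1-\tfrac{1.05t}a\bigr)^{29}\Bigr)\Bigr]<0.973 .
\]
Together with \eqref{last}, this gives $\V(29\lambda-R)\geq0.006\cdot15.32^{29}>5^{29}$. Theorem \ref{branch} is proved, and with it the first assertion of Theorem \ref{main}. \qed

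\subsection{Sharpness: odd unimodular lattices}\label{ssec:odd}

We use the degree criterion for uniruledness of \cite{BBFW} and \cite{Ba}, where the idea is attributed to Peterson.

Let $n=21$ or $22$. The even sublattice of $I_{2,n}$ has $d=4$, and its roots define reflections of $I_{2,n}$. Formula \eqref{degree} remains valid, with $|\beta-1|<0.001$. The ramification divisor $R$ for $\Or(I_{2,n})$ therefore satisfies
\[
\deg R\geq0.999\,w_n/2>\begin{cases}31&(n=21),\\23&(n=22).\end{cases}
\]
Thus $\deg(n\lambda-R)<0$. In the Baily--Borel compactification of $\mathcal{F}_{I_{2,n}}$, take a curve cut out by general members of a very ample multiple of $\lambda$. It avoids the boundary and the singular locus, and the canonical divisor has negative degree on it. By Miyaoka and Mori \cite{MM}, $\mathcal{F}_{I_{2,n}}$ is uniruled. This completes the proofs of Theorem \ref{main} and Corollary \ref{unimodular}. \qed

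\begin{thebibliography}{BBFW}

\bibitem[Ba]{Ba} I. Barros, \emph{A simple criterion for the uniruledness of an orthogonal modular variety}. arXiv:2503.16201.

\bibitem[BBFW]{BBFW} I. Barros, P. Beri, L. Flapan, B. Williams, \emph{Cones of Noether--Lefschetz divisors and moduli spaces of hyperk\"ahler manifolds}. arXiv:2407.07622.

\bibitem[Bo]{Bo} R. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}. Invent. Math. 132 (1998).

\bibitem[BKPS]{BKPS} R. Borcherds, L. Katzarkov, T. Pantev, N. Shepherd-Barron, \emph{Families of K3 surfaces}. J. Algebraic Geom. 7 (1998).

\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre, M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}. J. Algebraic Geom. 18 (2009).

\bibitem[BK]{BK} J. H. Bruinier, U. K\"uhn, \emph{Integrals of automorphic Green's functions associated to Heegner divisors}. Int. Math. Res. Not. (2003).

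\bibitem[GHS1]{GHS1} V. Gritsenko, K. Hulek, G. K. Sankaran, \emph{The Kodaira dimension of the moduli of K3 surfaces}. Invent. Math. 169 (2007).

\bibitem[GHS2]{GHS2} V. Gritsenko, K. Hulek, G. K. Sankaran, \emph{Hirzebruch--Mumford proportionality and locally symmetric varieties of orthogonal type}. Doc. Math. 13 (2008).

\bibitem[GN]{GN} V. Gritsenko, V. Nikulin, \emph{Automorphic forms and Lorentzian Kac--Moody algebras II}. Internat. J. Math. 9 (1998).

\bibitem[Ku]{Ku} S. Kudla, \emph{Integrals of Borcherds forms}. Compositio Math. 137 (2003).

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}. Springer, 2004.

\bibitem[Ma]{Ma} S. Ma, \emph{On the Kodaira dimension of orthogonal modular varieties}. Invent. Math. 212 (2018); arXiv:1701.03225.

\bibitem[Mc]{Mc} W. McGraw, \emph{The rationality of vector valued modular forms associated with the Weil representation}. Math. Ann. 326 (2003).

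\bibitem[MM]{MM} Y. Miyaoka, S. Mori, \emph{A numerical criterion for uniruledness}. Ann. of Math. 124 (1986).

\bibitem[MS]{MS} M. K.-H. M\"uller, N. R. Scheithauer, \emph{Eisenstein series for orthogonal groups and Kneser neighbours}. arXiv:2610.26697.

\bibitem[Mu]{Mu} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}. Invent. Math. 42 (1977).

\bibitem[Ni]{Ni} V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}. Math. USSR Izv. 14 (1980).

\bibitem[Se]{Se} J.-P. Serre, \emph{A course in arithmetic}. Springer, 1973.

\bibitem[St]{St} F. Str\"omberg, \emph{Weil representations associated with finite quadratic modules}. Math. Z. 275 (2013).

\bibitem[Ta]{Ta} Y.-S. Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}. Invent. Math. 68 (1982).

\bibitem[We]{We} A. Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}. Acta Math. 113 (1965).

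\end{thebibliography}

\end{document}
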